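\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\parskip=\medskipamount

\begin{document}
\title[Total curvature of shortest paths]%
{Total curvature of shortest paths on boundaries
of convex bodies in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be the boundary of a convex body in $\R^d$.
We show that the total curvature of a shortest path on $\Sigma$
is bounded by a number which depends only on $d$. For $d=3$ this is a
theorem of Lebedeva and Petrunin. We also show that the optimal bound
grows at least like $\sqrt d$.
\end{abstract}

\maketitle

\section{Introduction}

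Consider a closed convex set $K\subset\R^d$ with non-empty interior and
boundary $\Sigma$. A \emph{shortest path} on $\Sigma$ is a curve
$\gamma:[0,L]\to\Sigma$, parametrized by arc length, which minimizes
length among all curves in $\Sigma$ with the same endpoints.
Its \emph{total curvature} $T(\gamma)$ is the supremum, over all
polygons inscribed in $\gamma$, of the sum of the exterior angles.
If $\gamma$ is smooth then
\[T(\gamma)=\int_0^L|\gamma''(t)|\,dt.\]

The study of geodesics on $\Sigma$ as curves in space goes back to
Liberman \cite{L41}. Usov \cite{U76} bounded their total curvature when
$\Sigma$ is the graph of a convex function with given Lipschitz constant.
Agarwal, Har-Peled, Sharir and Varadarajan \cite{AHSV97} asked
whether for shortest paths on convex surfaces in $\R^3$ there is a bound
which does not depend on the surface (see also \cite{P97}).
B\'ar\'any, Kuperberg and Zamfirescu \cite{BKZ03} gave a bound in terms
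of the radii of an inscribed and a circumscribed ball, and they showed
that the total curvature can exceed $2\pi$. The question was answered
affirmatively by Lebedeva and Petrunin \cite{LP18}. Their proof applies
the Gauss--Bonnet formula to discs which the path cuts out of the surface,
and it is specific to $\R^3$. To our knowledge, the same question
has remained open in every dimension $d\geq4$.

Our first goal is to answer it in all dimensions.

\begin{theorem}\label{thm1}
For every $d\geq2$ there is a number $C(d)$ with the following property.
If $K\subset\R^d$ is closed and convex with non-empty interior, then every
shortest path $\gamma$ on $\partial K$ satisfies $T(\gamma)\leq C(d)$.
\end{theorem}

No smoothness and no curvature pinching is assumed. Note that it is not
enough to require that $\gamma$ is a geodesic without conjugate points,
as a long helix on a round cylinder shows.

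For $d=4$, a simple closed geodesic on the boundary of a compact convex
body is a knot in a three-sphere. The work of Milnor \cite{M50} converts
Theorem \ref{thm1} into a restriction on its knot type.

\begin{cor}
Let $\Sigma\subset\R^4$ be a smooth closed hypersurface with positive
principal curvatures. If a simple closed geodesic on $\Sigma$
can be divided into $k$ shortest paths, then its bridge number is at most
$kC(4)/2\pi$.
\end{cor}

Our second result shows that the bound in Theorem \ref{thm1} has to
depend on the dimension.

\begin{theorem}\label{thm2}
For every $n\geq2$ there is a convex polyhedron in $\R^{2n+2}$ whose
boundary contains a shortest path $\gamma$ with
$T(\gamma)\geq(n-1)/\sqrt{2n}$.
\end{theorem}

We do not determine the true growth of $C(d)$. The upper bound which
results from our proof is very large, and for $d=3$ it is much worse
than the one in \cite{LP18}.

Our argument has a parallel in work of Hainz and Hamenst\"adt \cite{HH}.
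They observed that the chords of a convex body in $\R^4$ pair positively,
under the symplectic form, with the Reeb direction at their endpoints.
Thus the \emph{linear filling} of a periodic Reeb orbit by chords is a
symplectic disc (Lemma 4.1 of \cite{HH}). Under a pinching condition on the
principal curvatures they also bounded the total curvature of orbits of
Maslov index three, and they drew topological conclusions from
\cite{M50}. A similar positivity holds for the lift of a geodesic to the
boundary of $K\times B\subset\R^{2d}$, where $B$ is the unit ball.
It bounds the variation of the tangent $\gamma'$ in the direction of every
long chord of $\gamma$, in a form which is a variant of Liberman's lemma
\cite{L41}. Minimality then takes the place of both the index
and the pinching assumption. The resulting constraints on $\gamma'$
resemble those on self-contracted curves, whose length is bounded in
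\cite{MP91,DDDL15,ST17}. That analogy suggested the induction on dimension
below, but no result from these papers is used.

In Section 2 we derive the estimates which come from convexity.
In Section 3 we use minimality to show that the tangent of a shortest
path makes only a bounded number of large steps.
Section 4 contains the proof of Theorem \ref{thm1} and of the corollary.
In Section 5 we construct the polyhedra for Theorem \ref{thm2}.

\section{Linear fillings of lifted geodesics}

In this section we obtain two estimates for the unit tangent of a
geodesic on a convex hypersurface. Neither of them requires that the
geodesic is minimizing.

From now on and up to Proposition \ref{induction}, let $K\subset\R^d$ be a
compact convex body with smooth boundary $\Sigma$, and let
$\gamma:[0,L]\to\Sigma$ be a shortest path. Write $u=\gamma'$, and let
$\nu(t)$ be the outer unit normal of $\Sigma$ at $\gamma(t)$. Then
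\[|u|=1,\qquad \langle u,u'\rangle=0,\qquad
u'=-\kappa\nu\quad\text{with }\kappa\geq0.\]

By an \emph{interval} we always mean a compact subinterval
$I=[a,b]$ of $[0,L]$ of length $|I|>0$. Define
\[T(I)=\int_I|u'|\,dt,\qquad \osc(I)={\rm diam}\,u(I),\qquad
m_I=\frac{\gamma(b)-\gamma(a)}{b-a}.\]
The vector $m_I$ is the mean of $u$ over $I$. In particular, if $t\in I$
and if $J,J'\subset I$ are intervals, then $|u(t)-m_J|$ and $|m_J-m_{J'}|$
do not exceed $\osc(I)$. For every $x\in\R^d$ we have
\begin{equation}\label{variance}
\frac1{|I|}\int_I|x-u(r)|^2\,dr=|x-m_I|^2+1-|m_I|^2.
\end{equation}

Equip $\R^d\times\R^d$ with the symplectic form
$\omega((x,y),(x',y'))=\langle y,x'\rangle-\langle x,y'\rangle$, and let
$B\subset\R^d$ be the closed unit ball. The curve $\Gamma=(\gamma,u)$ is a
generalized characteristic on the boundary of the convex body $K\times B$,
a gliding trajectory in the terminology of \cite{AO14}.
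For every $z=(x,y)\in K\times B$ we have
\begin{equation}\label{chord}
\omega(\Gamma(t)-z,\Gamma'(t))=
1-\langle y,u(t)\rangle+\kappa(t)\langle\gamma(t)-x,\nu(t)\rangle\geq0.
\end{equation}
In other words, the filling of $\Gamma$ by the chords issuing from $z$ has
non-negative symplectic area density. This is the counterpart of Lemma 4.1
of \cite{HH}.

For $s,t\in[0,L]$ put
\[\Phi_s(t)=\int_s^t|u(t)-u(r)|^2\,dr
=2(t-s)-2\langle u(t),\gamma(t)-\gamma(s)\rangle.\]

\begin{lemma}\label{monotone}
For every $s$ the function $\Phi_s$ is non-decreasing on $[0,L]$, with
derivative $\Phi_s'(t)=2\langle\gamma(s)-\gamma(t),u'(t)\rangle$.
\end{lemma}
\begin{proof}
The formula for the derivative follows from $|u|=1$. Its right hand side is
twice the expression \eqref{chord} for $z=(\gamma(s),u(t))$.
\end{proof}

The first estimate controls the variation of $u$ in the direction of a chord.

\begin{lemma}\label{variation}
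If $J\subset I$ are intervals then
\[\int_I|\langle m_J,u'(t)\rangle|\,dt\leq\frac{|I|}{|J|}\osc(I)^2.\]
\end{lemma}
\begin{proof}
Let $J=[a,b]$ and $I=[t_0,t_1]$. By Lemma \ref{monotone},
\[2|J|\,|\langle m_J,u'\rangle|=|\Phi_b'-\Phi_a'|\leq\Phi_a'+\Phi_b'.\]
For $s\in I$ we have
\[\Phi_s(t_1)-\Phi_s(t_0)\leq\bigl((t_1-s)+(s-t_0)\bigr)\osc(I)^2
=|I|\osc(I)^2.\]
Now integrate over $I$ and use this with $s=a$ and $s=b$.
\end{proof}

The second estimate says that within a short time, $u$ cannot move away
from a suitable mean and come back.

\begin{lemma}\label{return}
Let $I$ be an interval with $\osc(I)\leq\sigma$, and let
$J=[t_1,t_2]\subset I$ be an interval with $|J|\leq\tau|I|$ where
$\tau\leq1/3$. Then there are an interval $J^*\subset I$ with
$|J^*|\geq|I|/3$ and an index $i\in\{1,2\}$ such that
\[|u(t)-m_{J^*}|^2\leq|u(t_i)-m_{J^*}|^2+3\tau\sigma^2
\quad\text{for all }t\in J.\]
\end{lemma}
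\begin{proof}
Write $I=[a,b]$. Let $J^*$ be the longer one of $[a,t_1]$ and $[t_2,b]$, so
that $|J^*|\geq|I|/3$. If $J^*=[a,t_1]$ then Lemma \ref{monotone} gives for
$t\in J$
\[\int_{J^*}|u(t)-u(r)|^2dr\leq\Phi_a(t)\leq\Phi_a(t_2)\leq
\int_{J^*}|u(t_2)-u(r)|^2dr+|J|\sigma^2.\]
Divide by $|J^*|$ and use \eqref{variance} to obtain the claim with $i=2$.
If $J^*=[t_2,b]$ then the same argument, applied to the non-increasing
function $-\Phi_b$, gives the claim with $i=1$.
\end{proof}

\section{Oscillation of the tangent of a shortest path}

In this section we make use of the assumption that $\gamma$ is minimizing.
The goal is to divide any interval into a bounded number of pieces
on which the oscillation of $u$ is much smaller.

The nearest point projection onto $K$ does not increase length, and it maps
the complement of the interior of $K$ to $\Sigma$. Therefore each subarc of
$\gamma$ is shortest among all curves with the same endpoints
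which avoid the interior of $K$. We compare it with a curve which runs in two
tangent hyperplanes. Such comparison curves are familiar from algorithms for
approximate shortest paths \cite{HS98}. Let
\[h(s,t)=\langle\gamma(s)-\gamma(t),\nu(s)\rangle\geq0\]
be the distance of $\gamma(t)$ from the tangent hyperplane $H_s$
of $\Sigma$ at $\gamma(s)$.

\begin{lemma}\label{wedge}
If $J=[s,t]$ and $\langle\nu(s),\nu(t)\rangle\geq-1/2$ then
\[|J|^2(1-|m_J|^2)\leq4\,h(s,t)\,h(t,s).\]
\end{lemma}
\begin{proof}
The left hand side equals $(t-s)^2-|\gamma(t)-\gamma(s)|^2$.
If $\nu(s)=\nu(t)$ then $H_s=H_t$. The segment from $\gamma(s)$ to
$\gamma(t)$ then avoids the interior of $K$, and the left hand side vanishes.

Otherwise let $\vartheta\in(0,2\pi/3]$ be the angle between $\nu(s)$ and
$\nu(t)$. The hyperplanes $H_s,H_t$ bound a wedge with dihedral angle
$\pi-\vartheta$ which contains $K$. The points $\gamma(s),\gamma(t)$ lie on
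its two faces. Let $a,b$ be their distances from the ridge $H_s\cap H_t$, and
let $z$ be the distance between their orthogonal projections to the ridge.
Then $h(t,s)=a\sin\vartheta$, $h(s,t)=b\sin\vartheta$ and
\[|\gamma(t)-\gamma(s)|^2=a^2+b^2+2ab\cos\vartheta+z^2.\]
Unfolding the two faces yields a curve in $H_s\cup H_t$ from $\gamma(s)$ to
$\gamma(t)$ of length $\sqrt{(a+b)^2+z^2}$. It avoids the interior of $K$,
and consequently
\[(t-s)^2-|\gamma(t)-\gamma(s)|^2\leq2ab(1-\cos\vartheta)
=\frac{2\,h(s,t)\,h(t,s)}{1+\cos\vartheta}.\]
Since $\cos\vartheta\geq-1/2$, the lemma follows.
\end{proof}

For a helix, the mean of the tangent over many turns is far from all values
of the tangent. The next lemma rules out this behavior for shortest paths.

\begin{lemma}\label{flat}
For every $\delta\in(0,1)$ there is a number $\lambda(\delta)\in(0,1)$ with
the following property. Every interval $I$ contains an interval $J$ with
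$|J|\geq\lambda(\delta)|I|$ and a point $t\in J$ such that
$|u(t)-m_J|\leq\delta\osc(I)$.
\end{lemma}
\begin{proof}
Let $\sigma=\osc(I)$ and $q=\lceil96/\delta\rceil$. We first find, by the usual
pigeonhole argument on scales, a subarc which is close to a straight line.

For $k\geq0$ divide $I$ into $q^k$ intervals $Q$ of equal length, and let
$V_k\geq0$ be the average of $1-|m_Q|^2$ over these intervals.
By \eqref{variance} we have $V_0\leq\sigma^2$. If $Q_1,\dots,Q_q$ are the
intervals of the next generation which are contained in $Q$, then
$V_k-V_{k+1}$ is the average over $Q$ of
\[\frac1q\sum_{j=1}^q|m_{Q_j}-m_Q|^2.\]
Hence for some $k<q^2$ and some interval $Q=[a,b]$ of generation $k$, this
expression is at most $\sigma^2/q^2$. The Cauchy--Schwarz inequality gives
$\sum_j|m_{Q_j}-m_Q|\leq\sigma$. Thus the vector
$\gamma(t)-\gamma(a)-(t-a)m_Q$ has norm at most $\sigma|Q|/q$ at the endpoints
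of the intervals $Q_j$. Its derivative has norm at most $\sigma$, and therefore
\[|\gamma(t)-\gamma(a)-(t-a)m_Q|\leq\eta:=2\sigma|Q|/q
\quad\text{for all }t\in Q.\]

It follows that for $s,t\in Q$ we have
\begin{equation}\label{depth}
|h(s,t)-(s-t)\langle m_Q,\nu(s)\rangle|\leq2\eta.
\end{equation}
Let $[s_0,s_1]$ be the middle third of $Q$, and let $s\in[s_0,s_1]$. Since
$h(s,a)\geq0$ and $h(s,b)\geq0$, inequality \eqref{depth} shows that
$\frac13|Q|\,|\langle m_Q,\nu(s)\rangle|\leq2\eta$. Using \eqref{depth} again
we conclude that
\begin{equation}\label{shallow}
h(s,t)\leq4\eta\quad\text{for all }s,t\in[s_0,s_1].
\end{equation}

If $\langle\nu(s_0),\nu(s_1)\rangle\geq-1/2$ then put $J=[s_0,s_1]$. Otherwise
$|\nu(s_0)+\nu(s_1)|<1$. By the intermediate value theorem there is some
$r\in(s_0,s_1)$ with $\langle\nu(r),\nu(s_0)-\nu(s_1)\rangle=0$. For $i=0,1$
we then have
\[\langle\nu(r),\nu(s_i)\rangle=
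\tfrac12\langle\nu(r),\nu(s_0)+\nu(s_1)\rangle\geq-\tfrac12,\]
and we let $J$ be the longer one of $[s_0,r]$ and $[r,s_1]$.

In both cases $|J|\geq|Q|/6$, and Lemma \ref{wedge} applies to $J$.
Together with \eqref{shallow} it gives
\[\sqrt{1-|m_J|^2}\leq8\eta/|J|\leq96\sigma/q\leq\delta\sigma.\]
By \eqref{variance}, the number $1-|m_J|^2$ is the mean of $|u-m_J|^2$ over
$J$. Thus $|u(t)-m_J|\leq\delta\sigma$ for some $t\in J$, and we may take
$\lambda(\delta)=q^{-q^2}/6$.
\end{proof}

Lemma \ref{flat} is the only consequence of minimality which is needed in
the sequel. Combining it with Lemma \ref{variation} we obtain

\begin{proposition}\label{steps}
For every $\epsilon\in(0,1)$ there is a number $N(d,\epsilon)$ such that every
interval $I$ can be divided into at most $N(d,\epsilon)$ intervals $Q$ with
$\osc(Q)\leq\epsilon\osc(I)$.
\end{proposition}
\begin{proof}
Let $\sigma=\osc(I)$, $\delta=\epsilon/8$ and $\lambda=\lambda(\delta)$.
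Call an interval $Q\subset I$ \emph{large} if $\osc(Q)>\epsilon\sigma$.

Let $Q$ be large. Lemma \ref{flat} provides an interval $J\subset Q$ with
$|J|\geq\lambda|Q|$ and a point $t_Q\in J$ with
$|u(t_Q)-m_J|\leq\delta\sigma$. The derivative of $|u-m_J|^2$ equals
$-2\langle m_J,u'\rangle$. By Lemma \ref{variation}, the total variation of
this function on $Q$ is at most $2\sigma^2/\lambda$. Thus we can divide $Q$
into at most $N_1=\lceil2/(\lambda\delta^2)\rceil$ intervals on each of which
$|u-m_J|^2$ varies by at most $\delta^2\sigma^2$, and hence $|u-m_J|$ varies by
at most $\delta\sigma$. We call these intervals the \emph{children} of $Q$.

A large child $Q'$ contains a point at which $|u-m_J|>\epsilon\sigma/2$.
Therefore
\begin{equation}\label{separated}
|u(t)-u(t_Q)|\geq\epsilon\sigma/2-2\delta\sigma=\epsilon\sigma/4
\quad\text{for all }t\in Q'.
\end{equation}

Beginning with $I$, replace every large interval by its children, and repeat.
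Suppose that $Q_1\supset\dots\supset Q_l$ are large and that each is a child
of the preceding one. By \eqref{separated}, the points $u(t_{Q_i})$ have
pairwise distance at least $\epsilon\sigma/4$. They lie in a ball of radius
$\sigma$ in $\R^d$, so comparison of volumes gives $l\leq(1+8/\epsilon)^d$.
After at most this many rounds no large interval is left, and each round
multiplies the number of intervals by at most $N_1$.
\end{proof}

\section{Total curvature of shortest paths}

In this section we prove Theorem \ref{thm1} and the corollary.
For a linear subspace $E\subset\R^d$ let $P$ be the orthogonal projection
onto $E$, let $P^\perp={\rm Id}-P$, and put
\[\mu_E(I)=\int_I|Pu'(t)|\,dt.\]
We establish the following statement by downward induction on $k$.
\begin{enumerate}
\item[$(S_k)$] There is a number $C_k\geq1$, depending only on $d$ and $k$,
such that
\[T(I)\leq C_k\bigl(\mu_E(I)+\osc(I)\bigr)\]
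for every interval $I$ and every subspace $E$ of dimension $k$.
\end{enumerate}
Clearly $(S_d)$ holds with $C_d=1$, and $(S_0)$ is the bound we are after.

For the next two lemmas let $k<d$ and assume $(S_{k+1})$. Fix a subspace $E$ of
dimension $k$ and write $\mu=\mu_E$. We begin with two situations in which
a chord provides an additional direction of bounded variation.

\begin{lemma}\label{tilt}
For $\theta,\lambda\in(0,1]$ there is a number $A=A(d,k,\theta,\lambda)$ such
that the following holds for every $\sigma>0$ and every interval $I$ with
$\osc(I)\leq\sigma$.
\begin{enumerate}
\item If $I$ contains intervals $J_1,J_2$ of length at least $\lambda|I|$ with
$|P^\perp(m_{J_1}-m_{J_2})|\geq\theta\sigma$, then
$T(I)\leq A(\mu(I)+\sigma)$.
\item If $J\subset I$ is an interval and
$|P^\perp(u(t)-m_I)|\geq\theta\sigma$ for all $t\in J$, then
$T(J)\leq A(\mu(J)+\sigma)$.
\end{enumerate}
\end{lemma}
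\begin{proof}
Let $w\in\R^d$ satisfy $|w|\leq\sigma$ and $|P^\perp w|\geq\theta\sigma$.
The subspace $E+\R w$ has dimension $k+1$. The orthogonal projection $P'$ onto
it satisfies
\[|P'x|\leq|Px|+\frac{|\langle P^\perp w,x\rangle|}{\theta\sigma}
\leq\frac2\theta|Px|+\frac{|\langle w,x\rangle|}{\theta\sigma}.\]
Thus $(S_{k+1})$ gives for every interval $Q\subset I$
\begin{equation}\label{onemore}
T(Q)\leq C_{k+1}\Bigl(\frac2\theta\mu(Q)+
\frac1{\theta\sigma}\int_Q|\langle w,u'\rangle|\,dt+\sigma\Bigr).
\end{equation}

For the first part take $Q=I$ and $w=m_{J_1}-m_{J_2}$. By Lemma
\ref{variation}, the integral in \eqref{onemore} is at most
$2\sigma^2/\lambda$.

For the second part let $\epsilon=\theta/(2C_{k+1})$. Use Proposition
\ref{steps} to divide $J$ into at most $N(d,\epsilon)$ intervals $Q$ with
$\osc(Q)\leq\epsilon\sigma$. For each $Q$ choose $t_0\in Q$ and put
$w=u(t_0)-m_I$. Since $\langle u,u'\rangle=0$, we have on $Q$
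\[|\langle w,u'\rangle|=
|\langle u(t_0)-u,u'\rangle-\langle m_I,u'\rangle|
\leq\epsilon\sigma|u'|+|\langle m_I,u'\rangle|.\]
The first summand contributes at most $T(Q)/2$ to the right hand side of
\eqref{onemore}. Hence
\[T(Q)\leq2C_{k+1}\Bigl(\frac2\theta\mu(Q)+
\frac1{\theta\sigma}\int_Q|\langle m_I,u'\rangle|\,dt+\sigma\Bigr).\]
Now sum over $Q$. By Lemma \ref{variation}, the integrals add up to at most
$\sigma^2$.
\end{proof}

The following lemma is the main step of the induction. It applies to an
interval on which $u$ moves mostly in directions orthogonal to $E$.

\begin{lemma}\label{extend}
There is a number $D=D(d,k)\geq2$ with the following property.
Let $J\subset I$ be intervals such that
\[\rho:=\osc(J)>0,\qquad\mu(J)\leq\rho/2,\qquad\osc(I)\leq6\rho.\]
Then there is an interval $J'\subset I$ which intersects $J$ and satisfies
\[T(J')\leq D(\mu(J')+\rho),\]
and such that $J'$ contains an endpoint of $I$ or $\mu(J')\geq\rho/1024$.
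\end{lemma}
\begin{proof}
Put
\[\sigma=6\rho,\qquad\theta=\frac1{192},\qquad\tau=\frac1{9216},\qquad
\lambda=\tau\,\lambda(\theta),\]
where $\lambda(\theta)$ is as in Lemma \ref{flat}. Then
$\theta\sigma=\rho/32$ and $3\tau\sigma^2=3\rho^2/256$. Call an interval
$Q\subset I$ \emph{long} if $|Q|\geq\lambda|I|$. Write $v=P^\perp u$ and
$v_0=P^\perp m_I$.

If there is a long interval $Q$ with $|P^\perp m_Q-v_0|\geq\rho/32$, then by
the first part of Lemma \ref{tilt} we can take $J'=I$. Thus we may assume that
\begin{equation}\label{level}
|P^\perp m_Q-v_0|<\rho/32\quad\text{for every long interval }Q.
\end{equation}

The diameter of $v(J)$ is at least $\osc(J)-\mu(J)\geq\rho/2$. Hence there is
some $t'\in J$ with $|v(t')-v_0|\geq\rho/4$. Let $J'=[t_1,t_2]$ be the
connected component of
\[\{t\in I\mid|v(t)-v_0|\geq\rho/8\}\]
which contains $t'$. The second part of Lemma \ref{tilt} yields the required
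bound for $T(J')$. Suppose that $J'$ contains no endpoint of $I$. Then
\begin{equation}\label{ends}
|v(t_1)-v_0|=|v(t_2)-v_0|=\rho/8,
\end{equation}
and it remains to show that $\mu(J')\geq\rho/1024$.

We claim that $|J'|<\tau|I|$. Otherwise Lemma \ref{flat}, applied to $J'$,
gives a long interval $Q\subset J'$ and a point $t\in Q$ with
$|u(t)-m_Q|\leq\theta\sigma=\rho/32$. By \eqref{level} we then have
$|v(t)-v_0|<\rho/16$, which contradicts $t\in J'$.

Therefore Lemma \ref{return} applies to $J'\subset I$. It provides the mean $m$
of $u$ over a long interval and an index $i$ such that
\begin{equation}\label{noreturn}
|u(t')-m|^2-|u(t_i)-m|^2\leq3\rho^2/256.
\end{equation}
We split the left hand side into its parts in $E^\perp$ and in $E$.
By \eqref{level}, \eqref{ends} and the choice of $t'$,
\[|P^\perp(u(t')-m)|^2-|P^\perp(u(t_i)-m)|^2\geq
\Bigl(\frac{7\rho}{32}\Bigr)^2-\Bigl(\frac{5\rho}{32}\Bigr)^2
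=\frac{3\rho^2}{128}.\]
The vectors $P(u(t')-m)$ and $P(u(t_i)-m)$ have norm at most $\sigma$, and
their distance is at most $\mu(J')$. So their squared norms differ by at most
$2\sigma\mu(J')=12\rho\,\mu(J')$. Now \eqref{noreturn} shows that
$12\rho\,\mu(J')\geq3\rho^2/256$, which is what we wanted.
\end{proof}

\begin{proposition}\label{induction}
Statement $(S_k)$ holds for all $0\leq k\leq d$. In particular,
\[T(\gamma)\leq C_0\,{\rm diam}\,\gamma'([0,L])\leq2C_0.\]
\end{proposition}
\begin{proof}
Assume $(S_{k+1})$ and let $E,\mu,D$ be as above. Fix an interval $I_0$.
We claim that every point $t\in I_0$ with $u'(t)\neq0$ has a neighborhood
$U_t$ in $I_0$ which is an interval of one of the following two types.
\begin{enumerate}
\item[(a)] $T(U_t)\leq2049D\,\mu(U_t)$.
\item[(b)] $U_t$ contains an endpoint of $I_0$, and
$T(U_t)\leq3D\osc(I_0)$.
\end{enumerate}

Call an interval $J\subset I_0$ \emph{controlled} if it is a neighborhood of
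$t$ in $I_0$ and if $0<T(J)\leq D\osc(J)$. Since $u'(t)\neq0$ and $D\geq2$, all
sufficiently small interval neighborhoods of $t$ are controlled.

Let $J$ be controlled and let $\rho=\osc(J)$. If $\mu(J)>\rho/2$ then $J$ is of
type (a). Otherwise let $I\supset J$ be the connected component of
\[\{s\in I_0\mid|u(s)-u(t)|\leq3\rho\}\]
which contains $t$. Then $\osc(I)\leq6\rho$, and Lemma \ref{extend} provides an
interval $J'$. The union $J^+=J\cup J'$ is an interval, and
\[T(J^+)\leq2D\rho+D\mu(J').\]
If $\mu(J')\geq\rho/1024$ then $J^+$ is of type (a). If not, then
$T(J^+)\leq3D\rho$, and $J^+$ contains an endpoint $s$ of $I$. In the case that
$s$ is an endpoint of $I_0$, the interval $J^+$ is of type (b). In the remaining
case we have $|u(s)-u(t)|=3\rho$. Then $\osc(J^+)\geq3\rho$, so $J^+$ is
controlled, and we repeat the argument with $J^+$ in place of $J$.
Each repetition multiplies the oscillation by at least three. As the oscillation
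is bounded, the process stops, and the claim follows.

For $\eta>0$ the set $Z_\eta=\{t\in I_0\mid|u'(t)|\geq\eta\}$ is compact, so it
is covered by finitely many of the intervals $U_t$. If three intervals have a
common point then one of them lies in the union of the other two.
After discarding superfluous intervals we may therefore assume that no point
is covered more than twice. At most four of the remaining intervals contain an
endpoint of $I_0$. Consequently
\[\int_{Z_\eta}|u'|\,dt\leq4098D\,\mu(I_0)+12D\osc(I_0).\]
Letting $\eta\to0$ we obtain $(S_k)$ with $C_k=4098D$.
\end{proof}

We now drop the assumption that $K$ is smooth and compact. This completes the
proof of Theorem \ref{thm1}.

\begin{corollary}\label{general}
Let $K\subset\R^d$ be closed and convex with non-empty interior. Then every
shortest path $\gamma:[0,L]\to\partial K$ satisfies
$T(\gamma)\leq C(d):=\max\{2C_0,2\pi\}$.
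\end{corollary}
\begin{proof}
For $d=2$ the path is an arc of a convex curve, and $T(\gamma)\leq2\pi$.
Let $d\geq3$. After intersecting $K$ with a ball about $\gamma(0)$ of radius
larger than $L$, we may assume that $K$ is compact. We also assume that the
origin is an interior point of $K$.

With its length metric, $\partial K$ is an Alexandrov space of non-negative
curvature, and shortest paths in such a space do not branch (see Chapter 10 of
\cite{BBI01}). Thus for $0<a<b<L$, the arc $\gamma|[a,b]$ is the only shortest
path from $\gamma(a)$ to $\gamma(b)$.

Choose convex bodies $K_j$ with smooth boundary such that
$K\subset K_j\subset(1+1/j)K$. The nearest point projection onto $K_j$ maps
$(1+1/j)\gamma|[a,b]$ to a curve in $\partial K_j$ of length at most
$(1+1/j)(b-a)$. Let $\gamma_j$ be a shortest path on $\partial K_j$ with the same
endpoints, reparametrized with constant speed on $[a,b]$. A subsequence of
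$(\gamma_j)$ converges uniformly to a curve in $\partial K$ from $\gamma(a)$ to
$\gamma(b)$ of length at most $b-a$. By uniqueness, this curve is $\gamma|[a,b]$.

Every polygon inscribed in $\gamma|[a,b]$ is therefore a limit of polygons
inscribed in the curves $\gamma_j$. By Proposition \ref{induction}, the sum of
its exterior angles is at most $2C_0$. Finally, every polygon inscribed in
$\gamma$ is a limit of polygons inscribed in such arcs $\gamma|[a,b]$.
\end{proof}

The corollary from the introduction is now obtained as follows.

\begin{corollary}\label{bridge}
Let $\Sigma\subset\R^4$ be a smooth closed hypersurface with positive principal
curvatures, and let $\gamma$ be a simple closed geodesic on $\Sigma$ which can be
divided into $k$ shortest paths. Then the bridge number of the knot
$\gamma\subset\Sigma$ is at most $kC(4)/2\pi$.
\end{corollary}
\begin{proof}
Since $\gamma$ is smooth, its total curvature is at most $kC(4)$.
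By \cite{M50}, the total curvature of a closed curve equals $2\pi$ times the
average, over all unit vectors $e$, of the number of local maxima of
$\langle\cdot,e\rangle$ on the curve. Hence there is a unit vector $e$ such that
$\langle\cdot,e\rangle$ is a Morse function on $\gamma$ with at most
$kC(4)/2\pi$ local maxima. On $\Sigma$, this height function has precisely two
critical points, and they are non-degenerate. So the number of its local maxima
on $\gamma$ is an upper bound for the bridge number.
\end{proof}

\section{Boundaries of convex polyhedra of large dimension}

In this section we prove Theorem \ref{thm2}. The path will be a polygon
with $n$ edges of rapidly increasing lengths. We first choose the directions of
the edges and the normals of the faces which contain them.

Let $n\geq2$ and let $e_1,\dots,e_{2n}$ be the standard basis of $\R^{2n}$.
For $0\leq j\leq n$ define a unit vector in $\R^{2n}\times\R^2$ by
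\[c_j=\frac1{\sqrt2}\Bigl(\frac{e_{j+1}+\dots+e_{j+n}}{\sqrt n},\,
\cos\frac jn,\,\sin\frac jn\Bigr).\]
Then $\langle c_i,c_j\rangle=\varphi(|i-j|)$, where
\[\varphi(l)=\frac12\Bigl(1-\frac ln+\cos\frac ln\Bigr).\]
The function $\varphi$ is strictly decreasing and strictly concave on $[0,n]$.
Write $\varphi(1)=\cos2r$ with $r\in(0,\pi/4)$, and for $0\leq j\leq n-1$ put
\[u_j=\frac{c_j+c_{j+1}}{2\cos r},\qquad\nu_j=\frac{c_j-c_{j+1}}{2\sin r}.\]
The vectors $u_j,\nu_j$ are orthonormal. For $1\leq j\leq n-1$ we have
\begin{equation}\label{caps}
c_j=\cos r\,u_j+\sin r\,\nu_j=\cos r\,u_{j-1}-\sin r\,\nu_{j-1}.
\end{equation}

\begin{lemma}\label{signs}
\begin{enumerate}
\item $\langle c_j,\nu_i\rangle\leq-\sin r$ for $i<j$, with strict inequality
if $i\leq j-2$.
\item $\langle u_j,\nu_i\rangle<0$ for $i<j$, and
$\langle u_{j-1},\nu_j\rangle>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i<j$ we have
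$2\sin r\,\langle c_j,\nu_i\rangle=\varphi(j-i)-\varphi(j-i-1)$.
By concavity this is at most $\varphi(1)-\varphi(0)=-2\sin^2r$, with equality
only for $i=j-1$. This shows the first part, which implies that
$\langle u_j,\nu_i\rangle<0$ for $i<j$. Since $\varphi$ is decreasing, both
$\langle c_{j-1},\nu_j\rangle$ and $\langle c_j,\nu_j\rangle$ are positive,
and hence so is $\langle u_{j-1},\nu_j\rangle$.
\end{proof}

For positive numbers $\ell_0,\dots,\ell_{n-1}$ define
\[p_0=0,\qquad p_{j+1}=p_j+\ell_ju_j,\qquad t_0=0,\qquad t_{j+1}=t_j+\ell_j.\]
For $0\leq j\leq n-1$ let $H_j$ be the hyperplane through $p_j$ with normal
$\nu_j$. It also contains $p_{j+1}$. Consider the $1$-Lipschitz function
\[b_j(x)=t_j+\langle u_j,x-p_j\rangle.\]

\begin{lemma}\label{lengths}
The numbers $\ell_j$ can be chosen in such a way that the following holds for
$1\leq j\leq n-1$.
\begin{enumerate}
\item $\langle p_i-p_j,\nu_j\rangle<0$ for all $i<j$.
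\item $b_j(y)\leq|y|$ for all $i\leq j-2$ and all $y\in H_i\cap H_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that $\ell_0,\dots,\ell_{j-2}$ have been chosen. We show that both
conditions hold for $j$ if $\ell_{j-1}$ is large enough. By Lemma \ref{signs},
$\langle p_j,\nu_j\rangle\to\infty$ as $\ell_{j-1}\to\infty$. This gives the
first condition.

For $y\in H_j$, equation \eqref{caps} shows that
\[b_j(y)=t_j+\frac{\langle c_j,y-p_j\rangle}{\cos r}
=t_{j-1}-\frac{\langle c_j,p_{j-1}\rangle}{\cos r}
+\frac{\langle c_j,y\rangle}{\cos r},\]
where we used $\langle c_j,u_{j-1}\rangle=\cos r$. Let $i\leq j-2$. By Lemma
\ref{signs}, the component of $c_j$ orthogonal to $\nu_i$ has norm
$\alpha<\cos r$. If $y$ also lies in $H_i$ then
$\langle c_j,y\rangle\leq\alpha|y|+|\langle p_i,\nu_i\rangle|$. Thus
$b_j(y)\leq|y|$ as soon as $|y|$ exceeds a number which does not depend on
$\ell_{j-1}$. Since $|y|\geq\langle p_j,\nu_j\rangle$ on $H_j$, the second
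condition follows. The last number $\ell_{n-1}$ is arbitrary.
\end{proof}

Fix such numbers and put
\[K_j=\{x\mid\langle x-p_i,\nu_i\rangle\leq0\text{ for all }i\leq j\},
\qquad K=K_{n-1}.\]
By Lemma \ref{signs}, large positive multiples of $c_n$ are interior points of
$K$. Theorem \ref{thm2} is contained in the following proposition.

\begin{proposition}\label{example}
The polygon $\gamma$ with vertices $p_0,\dots,p_n$ is a shortest path on
$\partial K$, and $T(\gamma)\geq(n-1)/\sqrt{2n}$.
\end{proposition}
\begin{proof}
The second part of Lemma \ref{signs} and the first part of Lemma \ref{lengths}
show that all vertices lie in $K$. Each edge $[p_j,p_{j+1}]$ lies in the
supporting hyperplane $H_j$, and therefore $\gamma\subset\partial K$.

We claim that every curve in $\partial K_j$ from $0$ to a point $x\in H_j$ has
length at least $b_j(x)$. For $j=0$ this holds since $b_0(x)\leq|x|$. Let
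$j\geq1$ and let $y$ be the first point of the curve on $H_j$. As $b_j$ is
$1$-Lipschitz, it suffices to show that the subarc from $0$ to $y$ has length at
least $b_j(y)$. We have $0\notin H_j$, so this subarc lies in
$\partial K_{j-1}$, and $y\in H_i$ for some $i<j$.

If $i\leq j-2$ then the length of the subarc is at least $|y|\geq b_j(y)$ by
Lemma \ref{lengths}. If $i=j-1$ then by induction it is at least $b_{j-1}(y)$.
In this case $y$ and $p_j$ both lie in $H_{j-1}\cap H_j$, and \eqref{caps} gives
\[b_j(y)-b_{j-1}(y)=\langle u_j-u_{j-1},y-p_j\rangle
=-\tan r\,\langle\nu_{j-1}+\nu_j,y-p_j\rangle=0.\]
This proves the claim. Since $b_{n-1}(p_n)=t_n$ is the length of $\gamma$, the
polygon is a shortest path.

The exterior angle of $\gamma$ at $p_j$, $1\leq j\leq n-1$, is at least
\[|u_j-u_{j-1}|=\frac{|c_{j+1}-c_{j-1}|}{2\cos r}
\geq\frac12\sqrt{2-2\varphi(2)}\geq\frac1{\sqrt{2n}}.\]
Summation over $j$ yields the bound for the total curvature.
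\end{proof}

\end{document}
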